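\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,enumerate,cite,hyperref}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}

\newtheorem{definition}{Definition}
\newtheorem{conjecture}{Conjecture}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Esp}{\mathbb{E}}

\title{When Mirrors Lock a Quasicrystal:\\ Icosahedral Tilings at Positive Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Tilings by the two golden rhombohedra, with an energy that counts the violations of local rules, are the standard model of an icosahedral quasicrystal held together by short-range forces.
Physicists have predicted since the 1980s that this model has a \emph{locked phase} at positive temperature.
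We prove this for any strong local rules with full icosahedral symmetry, and for any small finite-range perturbation with the same symmetry.
At low temperature, the free energy has a cusp at the irrational icosahedral slope, and a random tiling in equilibrium is a perfect icosahedral tiling up to sparse finite islands.
In particular it has Bragg peaks, and its perp-space fluctuations do not grow with the distance.
The proof combines a renormalization scheme with a topological conservation law that comes from the mirrors of the icosahedron.
\end{abstract}

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

The first quasicrystal was icosahedral \cite{shechtman}, and its structure was soon modeled by tilings \cite{LS}.
The basic model is a tiling by two rhombohedra which digitizes an irrational three-dimensional subspace of $\R^6$, called its \emph{slope} \cite{KN}.
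To explain how short-range forces could select such a slope, one looks for \emph{local rules}: finitely many forbidden patterns whose absence enforces it.
Such rules exist in the icosahedral case \cite{katz,levitov,socolar}.
For rhombus tilings, Bédaride and Fernique \cite{BF15} traced their existence to the periodicities of some projections of the tiling, the \emph{subperiods}, and this led to a characterization in codimension two \cite{BF17}.\\

These results describe matter at zero temperature.
At any positive temperature the rules are broken with positive density, and it is no longer clear that they enforce anything.
Two behaviors have been proposed \cite{SLS,henley}.
In a \emph{locked} phase, the free energy grows linearly with the deviation from the ideal slope, and the tiling remains a perfect one with isolated mistakes.
In an \emph{unlocked} or \emph{random tiling} phase, the growth is only quadratic, and the order is no longer due to the rules.
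Penrose tilings are believed to be unlocked at every positive temperature \cite{TJ}.
In dimension three, a locked phase has been predicted by heuristic arguments \cite{SLS,kalugin} and observed in simulations \cite{JS,DS}.
The idea that local rules can stabilize a real quasicrystal rests on this prediction.\\

Does this locked phase exist?
The rigorous results that we know answer other questions.
Non-periodic Gibbs states have been obtained for interactions designed for this purpose, of infinite range in \cite{EM}, and of finite range in dimension four in \cite{MT}, by means of an error-correcting cellular automaton.
Kalugin and Katz \cite{KK} showed that a small density of defects can only slightly change the slope, but this does not say whether the slope does change in equilibrium.
The usual low-temperature theory does not apply.
There are uncountably many ground states, a defect of length $L$ can alter the tiling on an area $L^2$, and the entropy of the small excitations which live on this area could well pay for the defect.\\

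We prove that icosahedral tilings have a locked phase (Theorem~\ref{th:main}).
The tiles are the two uncolored rhombohedra, and the rules are any symmetric rules which characterize the perfect tilings.
No fine tuning is needed: one can add, for example, any small finite-range pair potential between the vertices.\\

The proof relies on two geometric facts.
The first one is that an isolated cluster of defects, however large, can be repaired (Proposition~\ref{prop:holes}).
The second one is a conservation law (Proposition~\ref{prop:count}): if a pattern is counted together with its images under the icosahedral group, then a modification of a perfect tiling changes the count by at most a constant times the number of defects it creates.
This is, for symmetric counts, the \emph{strict boundary condition} of Miękisz \cite{miekisz}, which is conjectured in \cite{EKM} to govern low-temperature stability.
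We obtain it by writing the count as an intersection number with a cycle of the six-dimensional torus.
Such a topological view of atomic surfaces and undulating cuts goes back to \cite{FHS,katz} (see also \cite{KK}).
The new point is that, thanks to the mirrors, \emph{every} symmetric count comes from a cycle.
This applies in particular to the free energy of small excitations, which thus cannot pay for large defects.
We then remove the defects scale by scale.
The hierarchy of islands that we use comes from \cite{gacs,DRS,BH}, the entropy bound follows the idea of \cite{FS}, and the iterated cluster expansion that of \cite{GKK}.\\

Section~\ref{sec:settings} defines the model.
Section~\ref{sec:locked} states the main result and discusses two examples, the second of which shows that some symmetry is needed.
Section~\ref{sec:geometry} is devoted to the geometry of defects, and Section~\ref{sec:temperature} completes the proof.

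%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Settings}
\label{sec:settings}

\subsection{Rhombohedra tilings}

Let $\tau=(1+\sqrt5)/2$ and $\OO=\Z[\tau]$.
A prime denotes the conjugation of $\mathbb{Q}(\sqrt5)$, applied entrywise to vectors and matrices.
The vectors
$$
v_1,v_2=(0,\pm1,\tau),\qquad v_3,v_4=(\pm1,\tau,0),\qquad v_5,v_6=(\tau,0,\pm1)
$$
and their opposites are the vertices of a regular icosahedron.
Let $W$ be its full symmetry group, of order $120$.
A \emph{tile} is a translate of the rhombohedron spanned by three of the $v_i$'s, and a \emph{tiling} is a face-to-face tiling of $\R^3$ by such tiles.
The \emph{pattern} of a tiling on a set $B$ is formed by the tiles which meet $B$.
Two tilings \emph{agree} on $B$ if they have the same pattern on $B$.
We write $B(z,\rho)$ for the closed ball, $B_L=B(0,L)$, and $|B_L|$ for its volume.\\

For $y\in\R^6$, set $\pi y=\sum y_iv_i$ and $\pi'y=\sum y_iv_i'$.
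The map $y\mapsto(z,w)=(\pi y,\pi'y)$ identifies $\R^6$ with $\R^3\times\R^3$.
We call $z$ the \emph{physical} coordinate and $w$ the \emph{internal} one.
An element $g\in W$ acts on $\R^6$ by a signed permutation of the $y_i$'s, which reads $(z,w)\mapsto(gz,g'w)$.
The map $\pi$ is injective on $\Z^6$, and unless otherwise stated we translate tilings so that their vertices lie in $\pi\Z^6$.
Each tile of a tiling $Y$ is then the projection of a unique unit face of $\Z^6$.
These faces form the \emph{lift} of $Y$.
It is the graph of a map $h_Y:\R^3\to\R^3$, which is Lipschitz with a constant independent of $Y$.
In particular, there are, up to translation, finitely many patterns on the balls of a given radius.

A tiling $Y$ is \emph{planar} with \emph{slope} $A$, where $A$ is a $3\times3$ matrix, if $h_Y(z)-Az$ is bounded.
The icosahedral slope is $A=0$, and physicists call $A$ the phason strain.

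\subsection{Walls and ideal tilings}

The \emph{roots} are the thirty unit vectors normal to the fifteen mirrors of $W$.
They form a root system of type $H_3$, and so do their conjugates, which we call \emph{internal roots}.
Each mirror contains exactly two of the $v_i$'s, and each pair is obtained once.

\begin{definition}
The \emph{walls} of a root $a$ are the affine $4$-planes
$$
\{(z,w)~|~\langle a,z\rangle=t',~\langle a',w\rangle=t\},\qquad t\in\OO.
$$
The planes $\langle a,z\rangle=t'$ and $\langle a',w\rangle=t$ are the \emph{physical plane} and the \emph{trace} of the wall.
A wall \emph{passes within $\rho$ of $z$} if its physical plane meets $B(z,\rho)$.
It \emph{separates} two internal points if its trace does.
\end{definition}

For example, the walls of $a=(1,0,0)$ have equations $y_3-y_4=p$, $y_5+y_6=q$, with $p,q\in\Z$, and the reflection in $a$ is
$$
y\mapsto y-(y_3-y_4)(e_3-e_4)-(y_5+y_6)(e_5+e_6).
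$$
These walls are directed by $e_1$, $e_2$, $e_3+e_4$ and $e_5-e_6$.
The last two vectors are the analogues of the subperiods of \cite{BF15}.
Since $W$ is transitive on roots, and since $\{(t,t')~|~t\in\OO\}$ is a lattice of $\R^2$ with dense projections on both axes, the following holds.
\begin{itemize}
\item[(W1)] The reflection in $a$ acts on each wall of $a$ as a translation by a vector of $\Z^6$.
\item[(W2)] If $a$ is orthogonal to $v_i$ and $v_j$, then any point whose coordinates other than $y_i,y_j$ are in $\Z+\frac12$ lies on a wall of $a$. Any point of a wall is at bounded distance from a point of $(\Z+\frac12)^6$ on this wall.
\item[(W3)] The traces of the walls of $a$ which pass within $1$ of a given point cut the internal space into slabs of bounded width. Among the walls which pass within $\rho\geq1$ of a given point, $O(\rho)$ have a trace which meets a given unit ball.
\item[(W4)] The set of walls is invariant under $W$, under $\Z^6$, and under the map $(z,w)\mapsto(\tau^2z,\tau^{-2}w)$.
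\end{itemize}

An internal point $w$ is \emph{generic} if it lies on no trace.
It then defines the canonical projection tiling $T_w$ \cite{KN,GR}, as follows.
For any three indices $k,l,m$ and any three numbers in $\Z+\frac12$, exactly one point of $\R^3\times\{w\}$ has these numbers as coordinates $y_k,y_l,y_m$.
The eight nearest points of $\Z^6$ span a unit face, and these faces form the lift of $T_w$.
Thus $h_{T_w}-w$ is uniformly bounded, and $\pi x$ is a vertex of $T_w$ if and only if $w-\pi'x$ belongs to the \emph{window} $\pi'[-\frac12,\frac12]^6$.
One has $T_w+\pi x=T_{w+\pi'x}$ for $x\in\Z^6$ and $gT_w=T_{g'w}$ for $g\in W$.

A tiling is \emph{legal} on a set if it agrees there with some $T_w$.
It is \emph{ideal} if it is legal on every ball.
Patterns and walls carry the same information:

\begin{lemma}\label{lem:walls}
There is $r_1\geq1$ such that, for generic $w,\tilde w$ and any $z\in\R^3$, $\rho\geq0$:
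\begin{enumerate}[(i)]
\item if no wall passing within $\rho+r_1$ of $z$ separates $w$ and $\tilde w$, then $T_w$ and $T_{\tilde w}$ agree on $B(z,\rho)$;
\item if $T_w$ and $T_{\tilde w}$ agree on $B(z,\rho+r_1)$, then no wall passing within $\rho$ of $z$ separates $w$ and $\tilde w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $y_k,y_l,y_m$ in $\Z+\frac12$ and let $y(w)$ be the point of $\R^3\times\{w\}$ with these coordinates.
Let $i,j,n$ be the other indices and $a$ a root orthogonal to $v_i$ and $v_j$.
Adding $v_i'$, $v_j'$ or $v_n'$ to $w$ adds $e_i$, $e_j$ or $e_n$ to $y(w)$.
Hence $y_n(w)$ is a non-constant affine function of $\langle a',w\rangle$.

Move $w$ along the segment to $\tilde w$.
The tile associated with $y(w)$ is unchanged until a fourth coordinate reaches $\Z+\frac12$.
By (W2), we then cross the trace of a wall which passes at bounded distance from this tile.
This proves (i).

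In (ii), $w-\tilde w$ is bounded since the two tilings share a vertex.
By (W2), a separating wall which passes within $\rho$ of $z$ thus contains a point $y^0\in(\Z+\frac12)^6$ at bounded distance from $B(z,\rho)\times\{w\}$.
Name the indices according to the root of this wall, and take $(y_k,y_l,y_m)=(y_k^0,y_l^0,y_m^0)$.
Then $y_n(w)$ and $y_n(\tilde w)$ lie on opposite sides of $y^0_n$.
The associated tile of $T_w$, which is at bounded distance from $B(z,\rho)$, is therefore not a tile of $T_{\tilde w}$.
\end{proof}

By (W3), the walls which pass within $\rho+r_1$ of the origin cut the window into $O(\rho^3)$ cells, for $\rho\geq1$.
There are thus, up to translation, $O(\rho^3)$ legal patterns on the balls of radius $\rho$ centered at a vertex.

\subsection{Local rules}

A \emph{local function} of \emph{radius} $\rho\geq1$ assigns to each vertex $x$ of each tiling $Y$ a real number $\varphi(Y,x)$, which depends only on the pattern of $Y-x$ on $B_\rho$.
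It is \emph{symmetric} if $\varphi(gY,gx)=\varphi(Y,x)$ for every $g\in W$.
We write $\|\varphi\|$ for its supremum norm, and we set $\varphi(Y,x)=0$ when $x$ is not a vertex of $Y$.

\begin{definition}
\emph{Local rules} are given by a local function $\delta$ with values in $\{0,1\}$ which vanishes on ideal tilings.
A vertex $x$ such that $\delta(Y,x)=1$ is a \emph{defect} of $Y$.
The rules are \emph{strong} if every tiling without defect is ideal, and \emph{symmetric} if $\delta$ is.
\end{definition}

The basic example is the \emph{$r$-atlas} rule, where $x$ is a defect when $Y$ is not legal on $B(x,r)$.
It is symmetric, and it is strong for $r$ large enough.
The existence of rules for these tilings goes back to \cite{katz,levitov}; Proposition~\ref{prop:holes} contains a proof of the statement just made.
We denote by $n_L(Y)$ the number of defects of $Y$ in $B_L$.

\subsection{Energy and temperature}

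Let $\delta$ be local rules and $\psi$ a local function, the \emph{perturbation}, both of radius at most $R$.
Given a tiling $T$, the \emph{boundary condition}, let $\Omega_L(T)$ be the finite set of the tilings which contain every tile of $T$ not included in $B_L$.
The energy, the partition function and the free energy at inverse temperature $\beta$ are
$$
H_L(Y)=\sum_{x\in B_{L+R}}(\delta+\psi)(Y,x),\qquad
Z_L(T)=\sum_{Y\in\Omega_L(T)}e^{-\beta H_L(Y)},
$$
$$
f_L(T)=-\frac{\log Z_L(T)}{\beta|B_L|}.
$$
The \emph{Gibbs distribution} gives to $Y\in\Omega_L(T)$ the probability $e^{-\beta H_L(Y)}/Z_L(T)$.

Consider boundary conditions $T_L$, with $L\to\infty$.
Draw a tiling from the Gibbs distribution on $\Omega_L(T_L)$ and translate it by a uniform random vector of $B_L$.
The space of all the tilings, in any position, is compact for the usual topology, where two tilings are close if they agree on a large ball after a small translation.
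The laws of our random tilings thus have weak limit points, which we call the \emph{limit states} of $(T_L)$.
They are invariant under translation.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The locked phase}
\label{sec:locked}

\subsection{Statement of the main result}

\begin{theorem}\label{th:main}
Consider strong symmetric local rules of radius at most $R$.
There are $\eta,\beta_0,c>0$ such that, for any symmetric perturbation $\psi$ of radius $R$ with $\|\psi\|\leq\eta$ and any $\beta\geq\beta_0$, there is $f\in\R$ with the following properties.
\begin{enumerate}[(i)]
\item Ideal boundary conditions are optimal: $f_L(T)\to f$ for every ideal tiling $T$, and the infimum of $f_L$ over all the tilings also tends to $f$.
\item The slope is locked: for every planar tiling $T$ of slope $A$,
$$
\liminf_{L\to\infty}f_L(T)\geq f+c\|A\|.
$$
\item Equilibrium is quasiperiodic. Assume that $f_L(T_L)\to f$, and let $X$ be a random tiling whose law is a limit state of $(T_L)$. Then $X$ almost surely determines an ideal tiling $X^\infty$, in a way that commutes with translations, such that for any $z\in\R^3$ and $t\geq1/c$,
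$$
\Prob\big(X\textrm{ and }X^\infty\textrm{ do not agree on }B(z,1)\big)\leq2e^{-\beta/4},
$$
$$
\Prob\big(|h_X(z)-h_X(0)|>t\big)\leq\exp(-c\beta t^c).
$$
\end{enumerate}
\end{theorem}

The last bound does not depend on $z$.
It is the probabilistic counterpart of the bounded thickness required of weak local rules in \cite{levitov,BF15}.\\

The order is also visible in diffraction.
For $\xi\in\R^3$, let $a_\rho(Y,\xi)$ be the modulus of $|B_\rho|^{-1}\sum e^{i\langle\xi,x\rangle}$, where $x$ ranges over the vertices of $Y$ in $B_\rho$.
For an ideal tiling, it converges as $\rho\to\infty$ to an amplitude $a(\xi)$ which does not depend on the tiling, and the $\xi$ with $a(\xi)>0$ generate a dense subgroup of rank six \cite{hof}.

\begin{corollary}
The random tiling $X$ almost surely has no period, and there is $C$, independent of $\beta$, such that for every $\xi$,
$$
\limsup_{\rho\to\infty}\Esp\big|a_\rho(X,\xi)-a(\xi)\big|\leq Ce^{-\beta/4}.
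$$
Each Bragg peak of the ideal tilings thus survives at low enough temperature, at exactly the same place.
\end{corollary}

\begin{proof}
A period $\pi x\neq0$ of $X$ is a period of $X^\infty$.
It shifts $h_{X^\infty}$ by $\pi'x\neq0$, which is impossible since this map is bounded.
The estimate holds because the vertices which belong to only one of $X$ and $X^\infty$ have mean density $O(e^{-\beta/4})$.
\end{proof}

Before proving Theorem~\ref{th:main}, we look at its hypothesis on two examples.

\subsection{First example: isotropic interactions}

Any finite-range interaction which is invariant under the isometries of $\R^3$ is symmetric.
One can thus take
$$
\psi(Y,x)=\mu+\sum_{\tilde x\neq x}V(|x-\tilde x|),
$$
where $\tilde x$ ranges over the vertices, $V$ is an arbitrary small function supported in $[0,R]$, and $\mu$ is a small chemical potential.
Such interactions are in general frustrated.
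Since the two rhombohedra have different volumes, $\mu$ favors one of them, and hence slopes where it is more frequent.
By Theorem~\ref{th:main}, the equilibrium slope nevertheless does not move at all when $\mu$, $V$ and the temperature vary.

\subsection{Second example: a perturbation without mirrors}

Without symmetry, stability fails already at zero temperature:

\begin{proposition}
There is a local function $\varphi$ such that, for any local rules and any perturbation $\eta\varphi$ with $\eta>0$, the energy of some ideal tiling can be lowered by modifying finitely many tiles.
\end{proposition}

\begin{proof}
Since the traces of each root are dense, the window contains a tetrahedron $\Delta$ bounded by four traces.
By Lemma~\ref{lem:walls}, there is a local function such that $\varphi(T_w,\pi x)$ is $-1$ if $w-\pi'x\in\Delta$, and $0$ otherwise.
Take $w_0$ in a facet of $\Delta$ and on only one trace.
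Let $P$ be the physical plane of the corresponding wall.
Let $T^+$ and $T^-$ be the ideal tilings obtained as limits of $T_w$ when $w$ tends to $w_0$ from inside and from outside $\Delta$.
They differ only inside the rhombic dodecahedra dual to the points of $\R^3\times\{w_0\}$ with four coordinates in $\Z+\frac12$.
These dodecahedra lie along $P$ and can be retiled independently of each other.

Start from $T^-$, and retile as in $T^+$ the dodecahedra along a disk of radius $\rho$ of $P$.
Except near the boundary circle, every pattern is that of $T^+$ or of $T^-$, so there are $O(\rho)$ defects.
As $\Delta$ has no two parallel facets, $\varphi(T^+,\pi x)\leq\varphi(T^-,\pi x)$ for every $x\in\Z^6$, with strict inequality when $w_0-\pi'x$ lies in the chosen facet.
These points $\pi x$ form a two-dimensional cut and project set of positive density, in a plane parallel to $P$.
The energy thus varies by at most $O(\rho)-c_0\eta\rho^2$, with $c_0>0$, and this is negative for large $\rho$.
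\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Geometry of defects}
\label{sec:geometry}

From now on, $C$ and the constants in $O(\cdot)$ depend only on the rules and on $R$.
Any further dependence is shown by a subscript.

\subsection{Filling holes}

A legal pattern tells on which side of the nearby walls its parameter $w$ lies.
We show that these local pieces of information fit together, even around a hole.
The first lemma says that it suffices to compare walls whose physical planes share a line.
It is an analogue over $\OO$ of the description of alcoves by Shi \cite{shi}.
One should read $t\in\Lambda_b$ as ``$\langle b,w\rangle>t$''.

\begin{lemma}\label{lem:signs}
Assume that each internal root $b$ is given a set $\Lambda_b\subset\OO$ with complement $-\Lambda_{-b}$, and that for some $K>0$:
\begin{enumerate}[(a)]
\item if $b_3=\lambda b_1+\mu b_2$, where $b_1,b_2$ are not collinear and $\lambda,\mu\in\OO$ are positive, then $\lambda\Lambda_{b_1}+\mu\Lambda_{b_2}\subset\Lambda_{b_3}$;
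\item $\Lambda_b$ contains every $t\in\OO$ such that $t<-K(1+|t'|)$.
\end{enumerate}
Then there is $w_*\in\R^3$ such that, for any finite set of pairs $(b,t)$, there are generic points $w$ arbitrarily close to $w_*$ for which $\langle b,w\rangle>t\Leftrightarrow t\in\Lambda_b$ holds on this set.
\end{lemma}

\begin{proof}
By changing roots into their opposites, we see that (a) also holds for the complements of the sets $\Lambda_b$, and that $t\notin\Lambda_b$ if $t>K(1+|t'|)$.\\

\noindent{\bf Each $\Lambda_b$ is an initial segment of $\OO$.}\\
Given $b_2$, let $b_1$ be an internal root at angle $4\pi/5$ from it.
Then $b_3=\lambda b_1+\mu b_2$ is an internal root for $(\lambda,\mu)=(\tau,\tau)$ and for $(\lambda,\mu)=(1,\tau)$.
Assume that $p\in\Lambda_{b_2}$, $q\notin\Lambda_{b_2}$ and $d:=p-q>0$.
If $t\in\Lambda_{b_1}$, then $t+\frac\mu\lambda d\in\Lambda_{b_1}$, since otherwise
$$
\lambda t+\mu p=\lambda\big(t+\tfrac\mu\lambda d\big)+\mu q
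$$
would lie both in $\Lambda_{b_3}$ and in its complement.
Thus $\Lambda_{b_1}$ is stable under the addition of $e=(m+n\tau)d$ for all integers $m,n\geq0$.
Since $\tau'<0$, we can choose them so that $e>K|e'|$.
For $t\in\Lambda_{b_1}$ and a large integer $k$, the fact that $t+ke\in\Lambda_{b_1}$ then contradicts (b).\\

\noindent{\bf The endpoints are linear.}\\
Let $t_b=\sup\Lambda_b$, which is finite.
Since $\OO$ is dense, $t_{-b}=-t_b$.
In the situation of (a) we get $\lambda t_{b_1}+\mu t_{b_2}\leq t_{b_3}$, and equality follows by taking opposites.
Now recall that, in a root system, any positive root $b$ which is not simple has a positive product with some simple root $b_0$, and that its reflection $b_1$ in $b_0$ is a positive root of smaller height \cite[Chap.~1]{humphreys}.
Thus
\begin{equation}\label{eq:height}
b=b_1+2\langle b,b_0\rangle b_0,
\end{equation}
where $2\langle b,b_0\rangle$ is a positive element of $\OO$.
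Choose $w_*$ such that $\langle b,w_*\rangle=t_b$ for the three simple roots.
By induction on the height, this holds for every $b$.\\

\noindent{\bf The walls through $w_*$.}\\
The internal roots $b$ such that $t_b\in\OO$ form a root system, possibly empty.
Let $P$ be the set of those with $t_b\in\Lambda_b$.
It contains exactly one of any two opposite roots of this system.
Choose a positive system which has the largest possible intersection with $P$.
Its simple roots are in $P$, because the reflection in a simple root $b_0$ changes the positive system only by replacing $b_0$ by $-b_0$.
By \eqref{eq:height} and (a), it is then equal to $P$.
There is thus a vector $u$ with $\langle b,u\rangle>0$ for all $b\in P$.
For small $\varepsilon>0$, any generic point close enough to $w_*+\varepsilon u$ is suitable.
\end{proof}

\noindent The second lemma is a finite version of the first one, uniform in the scale:

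\begin{lemma}\label{lem:shell}
For any $N\geq1$ there is $M_N\geq N$ with the following property.
Let $\rho>0$, $0\leq\sigma\leq N\rho$, and let $z\mapsto w(z)$ map the shell $\{\sigma\leq|z-z_0|\leq M_N\rho\}$ to generic points.
Assume that, whenever $|z-\tilde z|\leq\rho$, no wall passing within $\rho$ of $z$ separates $w(z)$ and $w(\tilde z)$.
Then there is a generic $w_0$ such that, for any $z$ in the shell with $|z-z_0|\leq N\rho$, no wall passing within $\rho$ of $z$ separates $w(z)$ and $w_0$.
\end{lemma}

\begin{proof}
Otherwise, consider a sequence of counterexamples in which $M_N$ tends to infinity.
By (W4), we can assume that $1\leq\rho<\tau^2$, and that $z_0$ and one value of $w$ on the inner sphere stay bounded.
By (W3), $w$ varies by $O(1)$ at each step of length $\rho$ in the shell, so that $|w(z)|=O_N(1+|z|)$.

Fix a wall.
Far enough in the sequence, the points of the shell within $\rho$ of its physical plane form a non-empty connected set.
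On this set, $w(z)$ thus stays on one side of the trace.
Up to extracting a subsequence, this side is eventually constant for each wall, and this defines sets $\Lambda_b$.
They satisfy (b), because the physical plane of the wall with trace $\langle b,w\rangle=t$ contains a point of the shell of norm $|t'|+O_N(1)$.
They also satisfy (a).
Indeed, by conjugation, the walls with traces
$$
\langle b_1,w\rangle=t_1,\qquad\langle b_2,w\rangle=t_2,\qquad\langle b_3,w\rangle=\lambda t_1+\mu t_2
$$
have physical planes which share a line.
This line eventually meets the shell at some point $z$, and the three sides are then those of the single point $w(z)$.

Let $w_*$ be given by Lemma~\ref{lem:signs}.
Take an open ball which contains $w_*$ and all the $w(z)$ with $|z-z_0|\leq N\rho$, along the whole sequence.
Only finitely many walls have a trace which meets this ball and pass within $(N+1)\tau^2$ of one of the centers $z_0$.
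Lemma~\ref{lem:signs} yields $w_0$ in this ball on the limit side of each of them.
Far enough in the sequence, $w_0$ satisfies the conclusion, a contradiction.
\end{proof}

\begin{proposition}\label{prop:holes}
The $r$-atlas rule is strong for $r$ large enough.
Moreover, for any strong local rules there are $C_1,M,\ell_*\geq1$ such that, for any tiling $Y$:
\begin{enumerate}[(i)]
\item if $\rho\geq1$ and $Y$ has no defect in $B(z,C_1\rho)$, then $Y$ is legal on $B(z,\rho)$;
\item if $\ell\geq\ell_*$ and the defects of $Y$ in $B(z_0,M\ell)$ all lie in $B(z_0,\ell)$, then there is a unique tiling which agrees with $Y$ on $\{|z-z_0|\geq2\ell\}$ and is legal on $B(z_0,5\ell)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\rho\geq r_1$ and $\sigma\leq N\rho$.
Assume that $Y$ agrees with some $T_{w(z)}$ on $B(z,3\rho)$ for each $z$ such that $\sigma\leq|z-z_0|\leq M_N\rho$.
By Lemma~\ref{lem:walls}(ii), we can apply Lemma~\ref{lem:shell}.
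By Lemma~\ref{lem:walls}(i), we get that
\begin{equation}\label{eq:shell}
Y\textrm{ is legal on }\{\sigma\leq|z-z_0|\leq N\rho\}.
\end{equation}

There is $d$ such that a tiling with no defect in $B(z,d)$ is legal on $B(z,3r_1)$.
This is clear for the $r$-atlas rule with $r$ large, and it holds by compactness for any strong rules.
Apply \eqref{eq:shell} with $N=6$, $\sigma=0$ and $\rho=2^nr_1$.
By induction on $n$, a tiling with no defect in $B(z,d+2^nM_6r_1)$ is legal on $B(z,3\cdot2^nr_1)$.
This proves the first claim and (i).

For (ii), take $\rho=\ell/(4C_1)$, $N=20C_1$, $\sigma=2\ell$ and $M=M_N+1$.
By (i) and \eqref{eq:shell}, $Y$ agrees with some $T_w$ on $\{2\ell\leq|z-z_0|\leq5\ell\}$.
We replace the tiles of $Y$ enclosed by this shell by those of $T_w$.
Assume that $T_{\tilde w}$ also agrees with $Y$ on this shell.
A wall which passes within $2\ell+r_1$ of $z_0$ has a physical plane which meets the sphere $|z-z_0|=3\ell$, so it does not separate $w$ and $\tilde w$ by Lemma~\ref{lem:walls}(ii).
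Hence $T_w$ and $T_{\tilde w}$ agree on $B(z_0,2\ell)$, which proves uniqueness.
\end{proof}

\noindent We now fix strong symmetric local rules.

\subsection{From subperiods to the cost of a strain}

As in \cite{levitov,BF15}, a subperiod prevents one component of $h_Y$ from drifting in one direction.
It follows that any strain has to be paid for with defects (compare with \cite{KK}):

\begin{lemma}\label{lem:strain}
For any tiling $Y$ and any $L\geq1$, there is a map $\bar h$, with the same Lipschitz bound as $h_Y$, such that $|\bar h-h_Y|=O(\sqrt L)$ and
$$
\int_{B_L}\|\nabla\bar h\|\leq Cn_L(Y)+O(L^{5/2}).
$$
\end{lemma}

\begin{proof}
Consider the linear forms $A\mapsto\langle a',Aq\rangle$ on $3\times3$ matrices, where $a$ is a root and $q$ a unit vector orthogonal to $a$.
If they all vanish at $A$, then $A^{\top}a'$ is collinear with $a$ for every root $a$.
Take two roots $a_1,a_2$ at angle $4\pi/5$ and write $A^\top a_i'=\lambda_ia_i$.
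The root $\tau(a_1+a_2)$ yields $\lambda_1=\lambda_2$, and the root $a_1+\tau a_2$ yields $\tau\lambda_1=\tau'\lambda_2$.
Hence $\lambda_1=0$, and $A=0$ since $a_1$ is arbitrary.
We can thus choose nine pairs $(a_i,q_i)$ which give a basis of the linear forms.

Consider a segment directed by $q_i$ which stays at distance at least $C$ from the defects.
At each of its points $z$, the tiling agrees with some $T_{w(z)}$ on $B(z,r_1+2)$.
The walls of $a_i$ which pass within $1$ of $z$ are the same for all these points.
By Lemma~\ref{lem:walls}(ii), applied by steps of length at most $1$, they separate no two of the $w(z)$.
By (W3), $\langle a_i',h_Y\rangle$ thus varies by $O(1)$ along the segment, whatever its length.
An arbitrary segment directed by $q_i$, with $m$ defects within distance $C$, consists of at most $m+1$ such segments and of a part of length $O(m)$.
The increment of $\langle a_i',h_Y\rangle$ between its endpoints is thus $O(1+m)$.

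Let $s=\sqrt L$, and let $\bar h$ be the convolution of $h_Y$ with the uniform probability measures on the nine segments $[0,sq_i]$.
The derivative of $\langle a_i',\bar h\rangle$ along $q_i$ is an average of increments on segments of length $s$, divided by $s$.
A given defect is close to the segment starting at $z$ for a set of points $z$ of volume $O(s)$.
The absolute value of this derivative thus has integral $O(L^3/s+n_L(Y)+sL^2)$ over $B_L$, where the last term accounts for the defects just outside $B_L$.
Summing over $i$ completes the proof.
\end{proof}

If $Y\in\Omega_L(T)$ and $T$ is planar with slope $A$, then the divergence theorem gives $\int_{B_L}\nabla\bar h=|B_L|A+O_T(L^{5/2})$.
Therefore
\begin{equation}\label{eq:strain}
\|A\|\,|B_L|\leq Cn_L(Y)+O_T(L^{5/2}).
\end{equation}

\subsection{From mirrors to a conservation law}

The next proposition is the key of the proof.
A modification bounded by a loop of defects of length $L$ can involve about $L^2$ tiles, but symmetric functions only feel the loop.

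\begin{proposition}\label{prop:count}
Let $\varphi$ be a symmetric local function of radius $\rho$.
\begin{enumerate}[(i)]
\item If $Y$ differs from some $T_w$ by finitely many tiles and has $n$ defects, then
$$
\Big|\sum_x\big(\varphi(Y,x)-\varphi(T_w,x)\big)\Big|\leq C\rho^{12}\|\varphi\|\,n.
$$
\item There is a number $m(\varphi)$, with $|m(\varphi)|\leq C\|\varphi\|$, such that for any tiling $Y$ and any $L\geq1$,
$$
\Big|\sum_{x\in B_L}\varphi(Y,x)-m(\varphi)|B_L|\Big|\leq C\rho^{12}\|\varphi\|\,n_L(Y)+O_\varphi(L^{5/2}).
$$
\end{enumerate}
\end{proposition}

\begin{proof}
We use polyhedral $3$-chains of $\R^6$ with real coefficients, and we denote their intersection number by a dot.\\

\noindent{\bf From the function to a chain.}\\
For generic $w$, set $F(w)=\varphi(T_w,0)$.
Then $\varphi(T_w,\pi x)=F(w-\pi'x)$ for $x\in\Z^6$, and $F(g'w)=F(w)$ for $g\in W$.
The function $F$ vanishes outside the window.
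By Lemma~\ref{lem:walls}(i), it is constant on the cells cut by the walls which pass within $\rho+r_1$ of the origin.
There are $O(\rho^3)$ cells where $F\neq0$, and each is a convex polytope with at most $30$ facets.

A vertex $u$ of such a cell $P$ has coordinates in $\mathbb{Q}(\sqrt5)$.
We lift it to the point $(u',u)\in\R^6$.
By conjugation, this point lies on every wall whose trace contains $u$.
Three of these walls have independent roots and pass within $\rho+r_1$ of the origin, so $|u'|=O(\rho)$.
Triangulate $P$ without new vertices and lift each simplex affinely, with the orientation of the internal space.
This yields a chain $\widehat P$ whose boundary is made of triangles, each contained in a wall.
Set
$$
\mathcal Z=\frac1{|W|}\sum_{g\in W}\det(g)\sum_PF(P)\,g\widehat P.
$$
This chain has $O(\rho^3)$ simplices, with coefficients at most $\|\varphi\|$ in absolute value, and it lies in a ball of $\R^6$ of radius $C_2\rho$ centered at the origin.
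Since $\det g'=\det g$ and $F$ is invariant, we have, for a suitable orientation of $\R^6$,
\begin{equation}\label{eq:flat}
(\R^3\times\{w\})\cdot(\mathcal Z+x)=F(w-\pi'x)=\varphi(T_w,\pi x).
\end{equation}

\noindent{\bf From the chain to a cycle.}\\
Let $\Delta$ be a boundary triangle of some $\widehat P$, and let $s$ be the reflection in the root of a wall which contains it.
By (W1), $s\Delta$ is a translate of $\Delta$ by a vector of $\Z^6$, with the same orientation.
The terms $\det(g)\,g\Delta$ and $\det(gs)\,gs\Delta$ thus cancel once they are summed over all the integer translations.
Hence the locally finite chain
$$
\widetilde{\mathcal Z}=\sum_{x\in\Z^6}(\mathcal Z+x)
$$
has no boundary.\\

\noindent{\bf From the tiling to a surface.}\\
Fix a periodic triangulation of the physical space by simplices of diameter at most $1$.
Let $\rho_1=2C_2\rho+r_1+\rho+1$.
At each node $z$, choose a generic $w(z)$ such that $Y$ agrees with $T_{w(z)}$ on $B(z,\rho_1)$ if there is one, and within distance $1$ of $h_Y(z)$ otherwise.
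Let $\Sigma$ be the graph of the piecewise affine interpolation of these values.
It is uniformly Lipschitz and stays at bounded distance from the lift of $Y$.
Since the values can be chosen in open sets, we can assume that $\Sigma$ is in general position with respect to the simplices of $\widetilde{\mathcal Z}$.

We claim that, if $\pi x$ is at distance at least $C\rho$ from the defects, then
\begin{equation}\label{eq:cut}
\Sigma\cdot(\mathcal Z+x)=\varphi(Y,\pi x).
\end{equation}
Indeed, $\mathcal Z+x$ lies above the ball $B=B(\pi x,C_2\rho)$.
Consider the nodes $z$ within distance $1$ of $B$.
By Proposition~\ref{prop:holes}(i), the tilings $T_{w(z)}$ all agree with $Y$ on $B(\pi x,C_2\rho+r_1+\rho)$.
By Lemma~\ref{lem:walls}(ii), the points $w(z)$ thus lie in a same open convex cell cut by the walls whose physical plane meets $B$.
Above $B$, the straight homotopy from $\Sigma$ to one of the planes $\R^3\times\{w(z)\}$ then meets no wall.
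It therefore avoids the boundary of $\mathcal Z+x$, and \eqref{eq:cut} follows from \eqref{eq:flat}.

For the other $x$, both sides of \eqref{eq:cut} vanish unless $x$ is within $O(\rho)$ of the lift of $Y$.
This leaves $O(\rho^6)$ points $x$ per defect.
For each of them, both sides are $O(\rho^6\|\varphi\|)$, because each simplex of $\mathcal Z+x$ meets $O(\rho^3)$ simplices of $\Sigma$, each at most once.
The total error in \eqref{eq:cut} is thus $O(\rho^{12}\|\varphi\|)$ per defect.\\

\noindent{\bf Finite modifications.}\\
In (i), the surfaces associated with $Y$ and $T_w$ can be chosen equal outside a bounded set.
Their difference is a finite cycle of $\R^6$, hence a boundary.
Its intersection number with the cycle $\widetilde{\mathcal Z}$ is zero, and (i) follows.\\

\noindent{\bf Large balls.}\\
Let $\Sigma_L$ be the union of the simplices of $\Sigma$ whose physical projection meets $B_L$.
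By the above,
$$
\sum_{x\in B_L}\varphi(Y,x)=\Sigma_L\cdot\widetilde{\mathcal Z}+O\big(\rho^{12}\|\varphi\|\,n_L(Y)\big)+O_\varphi(L^2).
$$
Translate $\Sigma_L$ by a vector $y\in[0,1]^6$ in general position.
Since $\widetilde{\mathcal Z}$ is a cycle, the intersection number changes only through the $O(L^2)$ prisms swept by the boundary of $\Sigma_L$, hence by $O_\varphi(L^2)$.
Now, for two simplices with edge vectors $u_1,u_2,u_3$ and $u_4,u_5,u_6$, the integral of the intersection number over all the translations is $\det(u_1,\ldots,u_6)/36$.
Averaging over $y$ thus gives
$$
\Sigma_L\cdot\widetilde{\mathcal Z}=\int_{\Sigma_L}\Theta+O_\varphi(L^2),
$$
where $\Theta$ is a constant $3$-form, of norm $O(\rho^6\|\varphi\|)$, which depends only on $\mathcal Z$.
By Stokes' formula, we can replace $\Sigma_L$ by the graph over $B_L$ of the map $\bar h$ of Lemma~\ref{lem:strain}, with an error $O_\varphi(L^{5/2})$.
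The integrand is then a polynomial in the bounded matrix $\nabla\bar h$.
It differs from its constant term $m(\varphi)$ by $O(\rho^6\|\varphi\|\,\|\nabla\bar h\|)$, and Lemma~\ref{lem:strain} yields the estimate in (ii).
Applying it to an ideal tiling shows that $|m(\varphi)|\leq C\|\varphi\|$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Positive temperature}
\label{sec:temperature}

\subsection{Islands and droplets}

We fix a large integer $Q$ and a large length $\ell_0\geq\max(R,\ell_*)$, which depend only on the rules and on $R$, and we set
$$
\ell_k=Q^k\ell_0,\qquad s_k=\ell_{k+1}/10.
$$
In a tiling of $\Omega_L(T)$, we \emph{mark} the vertices outside $B_L$, and in this section we count marked vertices as defects.
This does not change $n_L$, and we keep the energy $H_L$ as defined above.
Marks are regarded as a part of the patterns.
The constructions below will thus see the boundary only locally.

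\begin{definition}
A \emph{$k$-island} of a set $D\subset\R^3$ is a non-empty subset $I$ of diameter at most $\ell_k$ which is at distance more than $s_k$ from $D\setminus I$.
The islands of a tiling are those of its set of defects.
We denote by $\Omega^k$ the set of the tilings in $\Omega_L(T)$ with no $j$-island for $j<k$.
\end{definition}

A marked vertex is joined to infinity by marked vertices with bounded steps, so it belongs to no island.
Let $I$ be a $k$-island and $z_I$ its barycenter.
Since $Q$ is large, Proposition~\ref{prop:holes}(ii) applies with $z_0=z_I$ and $\ell=\ell_k$.
It \emph{repairs} $I$: the defects of $I$ disappear, the other ones are unchanged, and only tiles inside $B(z_I,2\ell_k)\subset B_L$ are modified.
Distinct $k$-islands are far apart and can be repaired simultaneously.
This maps $\Omega^k$ into $\Omega^{k+1}$.
Indeed, the remaining defects are at distance more than $s_k$ from the removed ones, so a $j$-island of the result, with $j\leq k$, would already have been a $j$-island.
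Starting from $X^{(0)}=X$, we let $X^{(k+1)}\in\Omega^{k+1}$ be obtained by repairing the $k$-islands of $X^{(k)}$.\\

Let us describe the inverse operation.
A \emph{$k$-droplet} $\gamma$ of $Y\in\Omega^k$ is a modification $Y^\gamma$ of $Y$ which adds to its defects a non-empty set $I$, such that:
\begin{itemize}
\item $I$ has diameter at most $\ell_k$, has no $j$-island for $j<k$, and is at distance more than $s_k$ from the defects of $Y$;
\item $Y$ is legal on $B(z_I,5\ell_k)$ and agrees with $Y^\gamma$ on $\{|z-z_I|\geq2\ell_k\}$.
\end{itemize}
We call $z_I$ the \emph{center} of $\gamma$ and write $|\gamma|$ for the cardinality of $I$.
A family $\Gamma$ of $k$-droplets is \emph{compatible} if their sets $I$ are at mutual distances more than $s_k$.
Performing them all yields a tiling $Y^\Gamma\in\Omega^k$.
By the uniqueness in Proposition~\ref{prop:holes}(ii), for $Y\in\Omega^{k+1}$ the map $\Gamma\mapsto Y^\Gamma$ is a bijection from the compatible families onto the tilings of $\Omega^k$ whose repair is $Y$.

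\subsection{Entropy of defects}

Fix nested cubic grids of meshes $\ell_0,\ell_1,\ldots$
A \emph{$k$-block} is a cube of the grid of mesh $\ell_{k+1}$.

\begin{lemma}\label{lem:entropy}
Any $k$-droplet satisfies $|\gamma|\geq2^k$.
A tiling of $\Omega^k$ has at most $C^n$ $k$-droplets with $|\gamma|=n$ and center in a given $k$-block.
The number of tilings $Y\in\Omega^k$ with $n_L(Y)=n$ is at most
$$
\exp\big(Cn+C(k+1)\ell_k^{-3}L^3+O_k(L^2)\big).
$$
\end{lemma}

\begin{proof}
We first show, by induction on $j\leq k$, that a defect $x$ of a tiling of $\Omega^k$ has at least $2^j$ defects within distance $\ell_j/4$.
Let $j<k$.
The defects in $B(x,\ell_j/2)$ do not form a $j$-island, so there is a defect $\tilde x$ with $\ell_j/2<|x-\tilde x|\leq\ell_j/2+s_j$.
The balls of radius $\ell_j/4$ around $x$ and $\tilde x$ are disjoint and included in $B(x,\ell_{j+1}/4)$.
This completes the induction and proves the first claim.

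Call a grid cube of side $\ell_j$ \emph{bad} if there is a defect within distance $2C_1\ell_j$ of it.
For $j\leq k$, a bad cube has $2^j$ defects within distance $O(\ell_j)$, and each defect is counted in this way for $O(1)$ cubes of this side.
Hence $n$ defects account for $O(2^{-j}n)$ bad cubes of side $\ell_j$.

Choose a reference vertex in each cube.
We describe the tiling on a cube of side $\ell_j$, relatively to its reference vertex, by telling whether the cube is bad and then as follows.
\begin{itemize}
\item If it is not bad, or if $j=0$, we give the pattern on the ball of radius $2\ell_j$ around the reference vertex. There are $O(\ell_j^3)$ choices, because in the first case this pattern is legal.
\item Otherwise, for each of its $Q^3$ subcubes, we give the relative position in $\Z^6$ of the reference vertex, among $O(\ell_j^6)$ choices, and then we describe the tiling on this subcube.
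\end{itemize}
Each described cube of side $\ell_j$ costs $O(j+1)$ bits.
If we start from cubes of side $\ell_k$, then their descendants cost in all $\sum_jO((j+1)2^{-j}n)=O(n)$ bits.

For a droplet, we start from the cubes of side $\ell_k$ which meet $B(z_I,2\ell_k)$.
There are $O(1)$ of them, chosen in $O(1)$ ways, and only the defects of $I$ can make them or their descendants bad.
Their reference vertices lift within $O(\ell_k)$ of the lift of $Y$.
The total cost is $O(k+1+n)=O(n)$.

For the last claim, we start from the cubes of side $\ell_k$ which meet $B_L$.
We locate each reference vertex from that of a neighboring cube, and the first one from $T$.
The marked vertices add $O_k(L^2)$ to the number of relevant defects.
\end{proof}

\subsection{Effective energy}

Two sets of blocks \emph{touch} if their closures intersect.
A \emph{$k$-animal} is a finite non-empty set $S$ of $k$-blocks whose closures have a connected union, and $|S|$ is its number of blocks.
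There is an absolute constant $C_0$ such that at most $C_0^n$ animals with $n$ blocks contain a given block.
We use the following case of the theorem of Kotecký and Preiss \cite{KP}.

\begin{quote}
Give real weights $\zeta(S)$ to the $k$-animals, finitely many of them non-zero.
Let $\Xi$ be the sum of $\prod\zeta(S_i)$ over the families of pairwise non-touching animals.
Assume that, for some $\kappa\geq0$ and every animal $S$, the sum of $|\zeta(\tilde S)|e^{(1+\kappa)|\tilde S|}$ over the animals $\tilde S$ touching $S$ is at most $|S|$.
Then $\log\Xi=\sum\Phi(\mathcal C)$, where $\mathcal C$ ranges over the finite sets of animals whose union is an animal, and $\Phi(\mathcal C)$ is a universal function of the weights and contacts of the animals in $\mathcal C$, which is zero if one of these weights is.
Moreover, the sum of $|\Phi(\mathcal C)|\exp(\kappa\sum_{S\in\mathcal C}|S|)$ over the $\mathcal C$ touching a given block is at most $1$.
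\end{quote}

\noindent For $Y\in\Omega^k$, define $F_k(Y)$ by
$$
e^{F_k(Y)}=\sum_{X\,:\,X^{(k)}=Y}e^{-\beta H_L(X)}.
$$
Thus $F_0=-\beta H_L$, and under the Gibbs distribution the law of $X^{(k)}$ is proportional to $e^{F_k}$.
Set $\kappa_k=2^k\beta/100$.

\begin{proposition}\label{prop:effective}
If $\eta$ is small enough and $\beta_0$ large enough, then for every $k$:
\begin{enumerate}[(i)]
\item $F_k(Y^\gamma)-F_k(Y)\leq-\beta|\gamma|/2-1$ for any $k$-droplet $\gamma$ of any $Y\in\Omega^k$;
\item on $\Omega^{k+1}$, one has $F_{k+1}-F_k=\sum_SU_{k,S}$, where $S$ ranges over the $k$-animals, finitely many terms are non-zero, and $|U_{k,S}|\leq e^{-\kappa_k|S|}$.
\end{enumerate}
The number $U_{k,S}(Y)$ is computed from the pattern of $Y$ on $S$ by a rule which does not depend on $L$ or $T$.
It is unchanged if a translation or an element of $W$ is applied together to the pattern, to $S$ and to the grids.
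It is zero if all the vertices of the pattern are marked.
\end{proposition}

\begin{proof}
We assume the result for all $j<k$.
The conditions imposed on $\eta$ and $\beta_0$ will not depend on $k$.\\

\noindent{\bf Symmetrization.}\\
Let $j<k$.
Extend $U_{j,S}$ by zero to the patterns where it is not defined.
Share its value equally among the vertices which lie in $S$.
Let $\varphi_{j,n}(Y,x)$ be the total amount that $x$ receives from the $j$-animals with $n$ blocks, averaged over the translations of the grids modulo $\ell_{j+1}$ and over their images under $W$.
This is a symmetric local function, which may read the marks.
Its radius is at most $2n\ell_{j+1}$ and its norm at most $(C_0e^{-\kappa_j})^n$.
Since $F_{j+1}-F_j$ does not depend on the grids, we have on $\Omega^k$
\begin{equation}\label{eq:Fk}
F_k(Y)=-\beta H_L(Y)+\sum_{j<k}\sum_{n\geq1}\sum_x\varphi_{j,n}(Y,x).
\end{equation}
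As $\ell_j$ and $\kappa_j$ both grow geometrically, we can choose $\eta$ and $\beta_0$ so that
\begin{equation}\label{eq:small}
CR^{12}\eta\leq\frac14
\qquad\textrm{and}\qquad
\sum_{j\geq0}\sum_{n\geq1}C(2n\ell_{j+1})^{12}(C_0e^{-\kappa_j})^n\leq1,
\end{equation}
where $C$ bounds the constants of Proposition~\ref{prop:count} and of the next paragraph.\\

\noindent{\bf The cost of a droplet.}\\
Let $\varphi$ be $\psi$ or one of the $\varphi_{j,n}$, and let $\rho$ be its radius.
A $k$-droplet $\gamma$ changes $\sum_x\varphi(Y,x)$ by at most $C\rho^{12}\|\varphi\|\,|\gamma|$.
If $\rho\geq\ell_k$, this holds because only $O(\rho^3)$ terms change.
If $\rho<\ell_k$, the terms which change read only the pattern on $B(z_I,4\ell_k)$, where $Y$ has no mark and agrees with some $T_w$.
The same modification made in $T_w$ creates exactly $|\gamma|$ defects, so Proposition~\ref{prop:count}(i) applies.
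By \eqref{eq:Fk} and \eqref{eq:small},
$$
F_k(Y^\gamma)-F_k(Y)\leq(-\beta+\beta/4+1)|\gamma|,
$$
which gives (i).\\

\noindent{\bf Short and long terms.}\\
We come back to fixed grids.
For $j<k$, call a $j$-animal $S$ \emph{short} if its diameter is at most $s_k/4$, and \emph{long} otherwise.
Let $\bar S$ be the $k$-animal formed by the $k$-blocks which contain a block of $S$.
A long animal satisfies $|S|\geq Q^{k-j}/80$.
It is covered by a walk through at most $2|S|$ successively touching blocks, and any $Q^{k-j}$ consecutive blocks of this walk lie in at most eight $k$-blocks.
Hence $|S|\geq Q^{k-j}|\bar S|/1000$.
For $Q\geq40000$, this gives $\kappa_j|S|/2\geq10\kappa_k|\bar S|$.

Fix $Y\in\Omega^{k+1}$.
For a $k$-animal $B$ and a compatible family $\Gamma$, let $V_B(\Gamma)$ be the sum of $U_{j,S}(Y^\Gamma)-U_{j,S}(Y)$ over $j<k$ and over the long $j$-animals $S$ with $\bar S=B$.
Each of these animals has a block in a given block of $B$.
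Thus, for $\beta_0$ large enough,
$$
|V_B(\Gamma)|\leq2e^{-10\kappa_k|B|}\sum_{j<k}Q^{3(k-j)}\sum_{n\geq1}(C_0e^{-\kappa_j/2})^n\leq e^{-9\kappa_k|B|}.
$$
A short term, like a term of $H_L$, is affected by at most one droplet of $\Gamma$.
Let $u(\gamma)$ be the exponential of the variation that $\gamma$ causes in $-\beta H_L$ and in the short terms.
The long terms vary by at most $1$ under a single droplet, so (i) gives $u(\gamma)\leq e^{-\beta|\gamma|/2}$.
We have obtained
\begin{equation}\label{eq:gas}
e^{F_{k+1}(Y)-F_k(Y)}=\sum_\Gamma e^{F_k(Y^\Gamma)-F_k(Y)}=\sum_\Gamma\prod_{\gamma\in\Gamma}u(\gamma)\prod_Be^{V_B(\Gamma)}.
\end{equation}

\noindent{\bf Cluster expansion.}\\
Define the \emph{support} of a droplet as the set of the $k$-blocks, at most eight, which meet $B(z_I,2s_k)$.
Both $u(\gamma)$ and the fact that $\gamma$ is a droplet of $Y$ depend only on the pattern of $Y$ on this support.
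Droplets whose supports do not touch are compatible.
The number $V_B(\Gamma)$ depends only on the pattern of $Y$ on $B$ and on the droplets whose support touches $B$.
The support of $B$ is $B$ itself.

Write $e^{V_B}=1+(e^{V_B}-1)$ in \eqref{eq:gas}, expand the product, and group the droplets and the selected animals $B$ according to the connected components of the union of their supports.
This turns \eqref{eq:gas} into the sum $\Xi$ for the weights
$$
\zeta(S)=\sum_{(\Gamma,\mathcal B)}\ \prod_{\gamma\in\Gamma}u(\gamma)\prod_{B\in\mathcal B}\big(e^{V_B(\Gamma)}-1\big),
$$
where $\Gamma$ is compatible, $\mathcal B$ is a set of $k$-animals, and the union of all the supports is $S$.
Set $\bar u(\gamma)=e^{-\beta|\gamma|/2}$ and $\bar u(B)=2e^{-9\kappa_k|B|}$.
Let $o$ range over the droplets and animals whose support contains a given block.
By Lemma~\ref{lem:entropy}, and since $\kappa_k\leq\beta|\gamma|/100$,
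$$
\sum_o\bar u(o)e^{3\kappa_k|\mathrm{supp}\,o|}
\leq27\sum_{n\geq2^k}C^ne^{-\beta n/2+24\beta n/100}+2\sum_{n\geq1}(C_0e^{-6\kappa_k})^n\leq1.
$$
It follows that
$$
|\zeta(S)|\leq e^{-3\kappa_k|S|}\prod_{\mathrm{supp}\,o\subset S}\Big(1+\bar u(o)e^{3\kappa_k|\mathrm{supp}\,o|}\Big)\leq e^{(1-3\kappa_k)|S|}.
$$
The hypothesis of Kotecký and Preiss thus holds with $\kappa=\kappa_k$ as soon as $27\sum_{n\geq1}(C_0e^{2-2\kappa_0})^n\leq1$.
Let $U_{k,S}(Y)$ be the sum of the $\Phi(\mathcal C)$ over the sets $\mathcal C$ with union $S$.
Their theorem gives (ii).

Finally, $u$, $V_B$, $\zeta$ and hence $U_{k,S}$ are given by local rules which inherit the invariance of the previous ones.
If all the vertices of the pattern on $S$ are marked, then no droplet has its support in $S$, and all the weights of animals included in $S$ vanish.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{th:main}]
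We take $\eta$ and $\beta_0$ as in Proposition~\ref{prop:effective}, and we increase $\beta_0$ when needed.
Below, $o(\cdot)$ refers to $L\to\infty$ with $k$ and $\beta$ fixed, and it is uniform in the tilings.\\

\noindent{\bf The free energy.}\\
In \eqref{eq:Fk}, restricting the sums to $x\in B_L$ and erasing the marks changes only terms where $x$ is within the radius of the function from the sphere $|z|=L$.
This costs $O_{k,\beta}(L^2)$.
We can then apply Proposition~\ref{prop:count}(ii) to $\psi$ and to each $\varphi_{j,n}$.
The error terms can be summed over $n$ by dominated convergence, since each of them can also be taken $O(\|\varphi_{j,n}\|L^3)$.
With \eqref{eq:small}, we get for $Y\in\Omega^k$
\begin{equation}\label{eq:global}
\big|F_k(Y)+\beta n_L(Y)-p_k|B_L|\big|\leq(\beta/4+1)\,n_L(Y)+o(L^3),
\end{equation}
where $p_k=-\beta m(\psi)+\sum_{j<k}\sum_nm(\varphi_{j,n})$.
The numbers $p_k$ converge, and we set $f=-\lim p_k/\beta$.

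If $T$ is ideal, then $T\in\Omega^k$ and $n_L(T)=0$, so that
$$
\log Z_L(T)\geq F_k(T)\geq p_k|B_L|-o(L^3).
$$
Hence $\limsup f_L(T)\leq f$.
For an arbitrary $T$, let $X$ follow the Gibbs distribution.
By \eqref{eq:global} and Lemma~\ref{lem:entropy},
\begin{align*}
Z_L(T)\,\Esp\big[e^{\beta n_L(X^{(k)})/2}\big]
&=\sum_{Y\in\Omega^k}e^{F_k(Y)+\beta n_L(Y)/2}\\
&\leq e^{p_k|B_L|+C(k+1)\ell_k^{-3}L^3+o(L^3)}\sum_{n\geq0}e^{(C+1-\beta/4)n}.
\end{align*}
The last sum is at most $2$.
Jensen's inequality then gives
\begin{equation}\label{eq:key}
f_L(T)\geq f+\frac{\Esp\big[n_L(X^{(k)})\big]}{2|B_L|}-\varepsilon_k-o(1),
\end{equation}
where $\varepsilon_k\to0$ does not depend on $L$ or $T$.
This proves (i).
Since $X^{(k)}\in\Omega_L(T)$, plugging \eqref{eq:strain} into \eqref{eq:key} and letting $L$ and then $k$ tend to infinity proves (ii).\\

\noindent{\bf Large islands are rare.}\\
Given $X^{(k+1)}=Y$, one has $X^{(k)}=Y^\Gamma$, where the law of $\Gamma$ is proportional to $e^{F_k(Y^\Gamma)}$.
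A droplet $\gamma\in\Gamma$ is also a droplet of $Y^{\Gamma\setminus\gamma}\in\Omega^k$.
By Proposition~\ref{prop:effective}(i), removing it multiplies the weight by at least $e^{\beta|\gamma|/2}$.
Thus $\Prob(\gamma\in\Gamma)\leq e^{-\beta|\gamma|/2}$.
By Lemma~\ref{lem:entropy}, for any $z$,
\begin{equation}\label{eq:rare}
\Prob\big(X^{(k)}\textrm{ and }X^{(k+1)}\textrm{ do not agree on }B(z,2)\big)\leq27\sum_{n\geq2^k}C^ne^{-\beta n/2}\leq e^{-2^k\beta/4}.
\end{equation}

\noindent{\bf Limit states.}\\
Let now $X$ be as in (iii).
Islands and repairs are defined in the same way for a tiling in any position and without marks.
The map $X\mapsto X^{(k)}$ commutes with translations and has finite range.
It is thus continuous, and it is not affected by marks which lie far enough.
Since a uniform point of $B_L$ is far from the boundary with probability tending to one, \eqref{eq:rare} passes to the limit, for the ball $B(z,1)$.
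By the Borel--Cantelli lemma, $X^{(k)}$ is almost surely eventually constant on every ball.
Its limit $X^\infty$ is a tiling, which agrees with $X$ on $B(z,1)$ except with probability $\sum_ke^{-2^k\beta/4}\leq2e^{-\beta/4}$.

Since $f_L(T_L)\to f$, inequality \eqref{eq:key} shows that the defects of $X^{(k)}$ have mean density at most $2\varepsilon_k$ in the limit state.
By Fatou's lemma, $X^\infty$ almost surely has no defect.
It is ideal because the rules are strong.

Last, a repair at step $j$ moves the lift by $O(\ell_j)$, and $h_{X^\infty}$ has uniformly bounded oscillation.
If no step $j\geq k$ changes the tiles at $0$ or at $z$, then $|h_X(z)-h_X(0)|\leq C\ell_k$.
This fails with probability at most $4e^{-2^k\beta/4}$.
As $2^k=(\ell_k/\ell_0)^{\log2/\log Q}$, the last bound of (iii) follows.
\end{proof}

\subsection{Limits of the method and a conjecture}

The dimension is used in Lemma~\ref{lem:shell}: a hole does not disconnect a plane, and two planes meet along a line which leaves the hole.
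Both facts fail for lines in the plane, in agreement with the expected behavior of Penrose tilings.
We have not tried to estimate $\beta_0$, and we say nothing about the unlocking transition observed at higher temperature in \cite{DS}.
We also assumed the rules to be strong, and we have not determined the smallest radius for which they can be.
The simplest rules only enforce the subperiods, like the alternation condition of Socolar \cite{socolar}.
We expect them to be sufficient:

\begin{conjecture}
The inequality of Theorem~\ref{th:main}(ii) holds at low temperature for any symmetric local rules which enforce the subperiods of the icosahedral slope.
\end{conjecture}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
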